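\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{question}{Question}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\var}{var}

\title{The Milnor fibre of a surface singularity\\ is not a topological invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct isolated surface singularities in $\C^3$ which have the same embedded topological type and whose Milnor fibres are not diffeomorphic. For each prime $p\ge5$ we obtain $(p+1)/2$ germs with homeomorphic Milnor fibrations and pairwise non-diffeomorphic Milnor fibres. For isolated singularities this cannot happen in any other dimension. The fibres are distinguished by a winding invariant of their boundary, which measures the canonical form along a cycle of the resolution graph. The topological equivalence comes from a surgery along a $3$-torus in $S^5$ that preserves the Seifert form.
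\end{abstract}

\section{Introduction}

\subsection{The purpose of the paper}

A reduced holomorphic germ $f:(\C^n,0)\to(\C,0)$ defines a hypersurface germ $X$, its link $K=X\cap S_\epsilon$ and its Milnor fibre $F=f^{-1}(\delta)\cap B_\epsilon$, where $0<\delta\ll\epsilon\ll1$. Two germs have the same \emph{embedded topological type} if a homeomorphism of $(\C^n,0)$ carries one zero set onto the other. By a theorem of L\^e \cite{Le}, this type determines the homotopy type of $F$. For isolated singularities with $n\ne3$ it determines $F$ up to diffeomorphism. This is classical for plane curves. For $n\ge4$ it holds because the topological type determines the Seifert form, and the Seifert form classifies the fibration \cite{Sa1,Du,Ka}.

For surfaces in $\C^3$ the fibre is a $4$-manifold, and this argument is not available. Pint\'er and Terpai \cite{PT} proved that the boundary $\partial F$ is a topological invariant for the images of finitely determined germs $(\C^2,0)\to(\C^3,0)$, and they left open whether $F$ itself is one. For comparison they recall that for isolated singularities one recovers $F\times\R$ from the link complement. We show that the Milnor fibre of a surface singularity is not a topological invariant, and that this fails already for isolated singularities.

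\subsection{Summary of the results}

\begin{thm}\label{th:main}
Let $p\ge5$ be a prime. There are polynomials $f_j\in\Q(e^{2\pi i/p})[z_0,z_1,z_2]$, indexed by $j\in\Z/p$, each with an isolated singularity of multiplicity $2p+3$ at the origin, with the following properties.
\begin{enumerate}[(a)]
\item For all $j,j'$ there is an orientation preserving homeomorphism of $S^5$ which carries the link of $f_j$ to the link of $f_{j'}$ and commutes with the Milnor fibrations. In particular, the germs have the same embedded topological type, and their Milnor fibres $F_j$ are homeomorphic.
\item $F_j$ and $F_{j'}$ are diffeomorphic if and only if $j'=\pm j$.
\end{enumerate}
The polynomials $f_j$ with $j\neq0$ are Galois conjugate to each other.
\end{thm}

The diffeomorphisms in (b) are not required to preserve the orientation or any structure on the boundary. Since $p$ is arbitrary, the number of smooth Milnor fibres within one embedded topological type is unbounded. Our germs are not images of finitely determined germs $(\C^2,0)\to(\C^3,0)$, and for that particular class the question of \cite{PT} stays open.

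Several related results should be kept apart from Theorem~\ref{th:main}. Laufer's singularities $x^2+y^7+z^{14}$ and $x^3+y^4+z^{12}$ have diffeomorphic links and different Milnor numbers \cite{La}, so their embedded types differ. Akhmedov and Ozbagci \cite{AO} found singularity links with exotic Stein fillings, but those are not constructed as Milnor fibres. Saeki \cite{Sa2} proved topological and stable uniqueness results for the fibrations of simple fibred $3$-knots in $S^5$. Seiberg--Witten theory has been applied to the monodromy of a single Milnor fibration in \cite{KLMM}.

\subsection{Summary of the methods}

The germs $f_j$ are superisolated singularities in the sense of Luengo \cite{Lu}. The tangent cone consists of four lines and a curve $B$ which has contact of order $p$ with each of them. Four such tangencies can be arranged in $p$ ways, indexed by a root of unity. This source of disconnected equisingular families goes back to Artal Bartolo \cite{Ar} and Shimada \cite{Sh}, who used three lines. With three lines the root of unity is detected by a local system on the complement of the curve, as in the linking invariant of \cite{AFG}. We use a quadrilateral, so that the degree of $B$ is prime to $p$. Then the Seifert form does not detect the root of unity, but the canonical form of the singularity does.

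For (b) we show that every diffeomorphism of the links is, up to complex conjugation, isotopic to a contactomorphism which preserves a winding invariant $\lambda\in\Z/p$. This refines the uniqueness of the contact structure proved by Caubel, N\'emethi and Popescu-Pampu \cite{CNP}. A theorem of Kronheimer and Mrowka \cite{KM} then makes $\pm\lambda$ an invariant of the smooth manifold $F$. The idea of comparing Chern classes of fillings in this way is due to Lisca and Mati\'c \cite{LM}.

For (a) we pass from $f_0$ to $f_j$ by twisting $B$ around one of the lines along an annulus. Auroux, Donaldson and Katzarkov \cite{ADK} related such braidings to Luttinger surgery and computed their effect on the canonical class. We lift the operation to a surgery in $S^5$ and show that it preserves the Seifert form. Theorems of Boyer \cite{Bo} and of Orson and Powell \cite{OP} then provide the homeomorphism.

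\subsection{Structure of the article}

Section~\ref{s:prel} collects the known results in the form we need. In Section~\ref{s:germs} we construct the germs. In Section~\ref{s:inv} we define the winding invariant and prove part (b) of Theorem~\ref{th:main}. Part (a) is proved in Section~\ref{s:top}, independently of Section~\ref{s:inv}. Section~\ref{s:que} contains a final remark and two questions.

\section{Preliminaries}\label{s:prel}

\subsection{Open books and Seifert forms}\label{ss:ob}

An open book on $S^5$ consists of a binding $K$ and a fibration $\pi:S^5\setminus K\to S^1$ which is standard near $K$. We denote its page by $F$ and its monodromy by $h$, with $h=\mathrm{id}$ on $\partial F=K$. All our open books have a simply connected page and a connected binding. An isolated singularity $f$ in $\C^3$ defines such an open book by $\pi=f/|f|$. Its page is the Milnor fibre, and $(B_\epsilon,X\cap B_\epsilon)$ is the cone over $(S_\epsilon,K)$ \cite{Mi}.

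The Seifert form on $H_2(F)$ is $\mathcal S(x,y)=\lk(x,y^+)$, where $y^+$ is $y$ pushed into a nearby page. The variation $\var:H_2(F,\partial F)\to H_2(F)$ of $h$ is an isomorphism. Up to universal signs, $\mathcal S(\var x,y)=x\cdot y$, and the intersection form is $\mathcal S+\mathcal S^{T}$ \cite{AGV}. The map $h_*-\mathrm{id}$ is the composition of $H_2(F)\to H_2(F,\partial F)$ with $\var$. Hence every class fixed by $h_*$ lies in the radical of the intersection form. The spin structure of $S^5$ induces spin structures on $F$ and $K$.

\begin{prop}\label{pr:top}
Consider two open books with pages $F,F'$, whose bindings are identified with one oriented spin manifold $K$. Let $\Lambda:H_2(F)\to H_2(F')$ be an isomorphism of the Seifert forms. Suppose that for $R=\Z$ and for every $R=\Z/N$ the map $\Lambda\otimes R$ commutes with the maps from $H_2(K;R)$ induced by inclusion. Then there is an orientation preserving homeomorphism of $S^5$ carrying one open book to the other.
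\end{prop}

\begin{proof}
The map $\Lambda^*$ commutes with the restrictions to $H^2(K)$. Indeed, for a class in $H^2(F')$ the difference of the two restrictions pairs trivially with $H_2(K;\Z/N)$ for all $N$, so it is zero.

Boyer \cite[Theorem 0.7, Proposition 0.8]{Bo} proved the following for compact simply connected smooth spin $4$-manifolds which induce the same spin structure on their common connected boundary. An isometry of the intersection forms which is compatible with the homology and cohomology of the boundary is induced by a homeomorphism that is the identity on the boundary. Let $H:F\to F'$ be such a homeomorphism for $\Lambda$.

The Seifert form determines the variation, so $h$ and $H^{-1}h'H$ have the same variation. By \cite[Theorem A]{OP}, two homeomorphisms of a compact simply connected $4$-manifold with connected boundary, which fix the boundary and have the same variation, are isotopic relative to the boundary. Hence the two mapping tori are homeomorphic over $S^1$ by the identity on their boundaries. This homeomorphism extends over the neighbourhoods of the bindings.
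\end{proof}

\subsection{The contact boundary of the Milnor fibre}

The complex tangencies of a strictly pseudoconvex hypersurface in a complex surface form a cooriented contact structure $\xi$. Contraction with an outward vector identifies the restriction of the canonical bundle $\Omega^2$ with $\xi^*$. We use this to identify trivializations of $\Omega^2$ with trivializations of $\xi$.

Let $f$ be an isolated singularity in $\C^3$. The form
\[
\omega_f=\dd z_0\wedge\dd z_1\wedge\dd z_2/\dd f
\]
trivializes $\Omega^2$ on $X\setminus\{0\}$ and on $F$. Letting $\delta\to0$ and applying Gray's theorem, we identify $\partial F$ with $K$ as a contact manifold, together with the homotopy class of $\omega_f$.

\begin{prop}\label{pr:KM}
Let $\Theta:F\to F'$ be a diffeomorphism between the Milnor fibres of $f$ and $f'$. Suppose that $\Theta$ restricts to a coorientation preserving contactomorphism of the boundaries. Then this restriction carries $\omega_f$ to a trivialization homotopic to $\omega_{f'}$.
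\end{prop}

\begin{proof}
Kronheimer and Mrowka define an invariant $SW$ on the set of spin$^c$ structures on $F$ which extend the one defined by $\xi$ on the boundary. A symplectic form $\varpi$ filling $\xi$ determines an element $\mathfrak s_\varpi$ of this set. By \cite[Theorem 1.1]{KM} we have $SW(\mathfrak s_\varpi)=\pm1$. Moreover, $SW(\mathfrak s)\ne0$ implies $[\varpi]\cup(\mathfrak s-\mathfrak s_\varpi)\ge0$, with equality only for $\mathfrak s=\mathfrak s_\varpi$.

The standard symplectic forms of $F$ and $F'$ are exact. Hence the form of $F$ and the pull-back of the form of $F'$ define the same element $\mathfrak s$. The relative Chern class $c_1(\mathfrak s,\tau)\in H^2(F,\partial F)$ therefore vanishes both for $\tau=\omega_f$ and for $\tau=\Theta^*\omega_{f'}$. These two trivializations differ by an element of $H^1(\partial F)$. This group injects into $H^2(F,\partial F)$, because $H^1(F)=0$.
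\end{proof}

\subsection{The plumbing structure of the link}

The minimal normal crossing resolution of a normal surface singularity presents the link as a plumbing of circle bundles. There is one fibred piece for each exceptional curve, and one torus for each double point of the exceptional divisor. The fibres are oriented as boundaries of complex discs.

\begin{thm}[Neumann \cite{Ne}, Popescu-Pampu \cite{PP}]\label{th:plumb}
Let $K,K'$ be links of normal surface singularities which are neither cyclic quotient nor cusp singularities. Every diffeomorphism $K\to K'$ preserves the orientation. It is isotopic to one which carries the plumbing tori to the plumbing tori and the fibres to the fibres, and so induces an isomorphism of the weighted resolution graphs.
\end{thm}

A diffeomorphism of the latter kind preserves the intersection number of the two fibres on each torus. So it either preserves the orientation of all fibres or reverses the orientation of all of them.

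\subsection{Superisolated singularities}\label{ss:sis}

Let $c$ be a reduced form of degree $d$ in $z_0,z_1,z_2$. Let $C\subset\PP^2$ be its zero set, with components $C_i$ of degree $d_i$. Let $\ell$ be a linear form whose zero line meets $C$ transversally at smooth points, and put $f=c+\ell^{d+1}$. We use the affine coordinates $x=z_1/z_0$, $y=z_2/z_0$, and denote a form and its dehomogenization by the same letter. After blowing up the origin, the strict transform $\widetilde X_0$ of $X$ has the equation
\begin{equation}\label{eq:strict}
c(x,y)+z_0\,\ell(x,y)^{d+1}=0
\end{equation}
in this chart. The surface $\widetilde X_0$ is smooth, and its exceptional curve is $C$. Where $\ell\neq0$, the pair $(\widetilde X_0,C)$ is locally isomorphic to $(\PP^2,C)$. On $\widetilde X_0$ we have $C_i\cdot C_{i'}=d_id_{i'}$ for $i\ne i'$, and $C_i^2=d_i^2-(d+1)d_i$. See \cite{Lu}.

The line in $\C^3$ over a point of $C_i\cap\{\ell=0\}$ lies in $X$, and its strict transform is transverse to $C_i$. Its Hopf circle therefore represents the meridian $m_i\in H_1(K)$ of $C_i$.

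\begin{lem}\label{le:tors}
We have $(d+1)d_i\,m_i=0$ in $H_1(K)$.
\end{lem}

\begin{proof}
The meridians satisfy $\sum_{i'}(C_i\cdot C_{i'})m_{i'}=0$, that is, $d_i\sum_{i'}d_{i'}m_{i'}=(d+1)d_im_i$. Summing over $i$ gives $\sum_{i'}d_{i'}m_{i'}=0$.
\end{proof}

\section{The singularities}\label{s:germs}

\subsection{The tangent cones}\label{ss:curves}

Fix a prime $p\ge5$, and put
\[
d=2p+3,\qquad q=x(x-1)y(y-1).
\]
Let $L_1,L_2,L_3,L_4$ be the lines $y=0$, $x=1$, $y=1$, $x=0$. They meet at the four vertices of the unit square and at two points $Q_1,Q_2$ at infinity. For a small number $\alpha$ and a $p$-th root of unity $\zeta$, consider the following linear functions on the four lines:
\begin{equation}\label{eq:l}
\begin{aligned}
l_1&=\alpha+x, & l_2&=1+\alpha+(1-\alpha)y,\\
l_3&=1+\zeta\alpha+(1-\zeta\alpha)x, & l_4&=\zeta\alpha+y.
\end{aligned}
\end{equation}
They agree at three of the vertices. At the origin $l_4=\zeta l_1$. So their $p$-th powers agree at all four vertices. Let $m$ be the linear combination of $1,x,y,xy$ which takes these four common values, and put
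\[
b_{\alpha,\zeta}=(1-y)\,l_1^p+x\,l_2^p+y\,l_3^p+(1-x)\,l_4^p-m+qu .
\]
Here $u$ is a polynomial of degree at most $p-2$ in each variable and of total degree at most $2p-5$. The restriction of $b_{\alpha,\zeta}$ to $L_i$ is $l_i^p$.

The polynomial $b_*=b_{0,\zeta}$ does not depend on $\zeta$. We choose $u(0,0)$ so that the coefficient of $xy$ in $b_*$ is $1$. We choose the other coefficients of $u$ to be generic rational numbers. Comparing the restrictions to the axes, we can write
\begin{equation}\label{eq:local}
b_{\alpha,\zeta}=xy\,v+(\alpha+x)^p+(\alpha+\zeta^{-1}y)^p-\alpha^p ,
\end{equation}
where $v$ is a polynomial in $x,y,\alpha$ which equals $1$ at $x=y=\alpha=0$.

\begin{lem}\label{le:curves}
For small $\alpha\ne0$ the curve $B=\{b_{\alpha,\zeta}=0\}\subset\PP^2$ is irreducible, of degree $2p-1$ and geometric genus $(p-1)^2$. The singular points of $L_1\cup L_2\cup L_3\cup L_4\cup B$ are the following:
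\begin{itemize}
\item four nodes, at the vertices of the square;
\item four points of type $A_{2p-1}$, at the zeros of the $l_i$;
\item two ordinary $(p+1)$-fold points, at $Q_1$ and $Q_2$.
\end{itemize}
At $\alpha=0$ the origin and the zeros of $l_1,l_4$ merge, and the other seven points keep their type.
\end{lem}

\begin{proof}
Regard $\{b_*=0\}$ as a curve of bidegree $(p,p)$ in $\PP^1\times\PP^1$. As $u$ varies, the base points of these curves are $(0,0)$, $(1,-1)$, $(-1,1)$ and $(\infty,\infty)$. For generic $u$ the curve is smooth at the last three of them. By Bertini's theorem it is then smooth away from the origin and transverse to the two rulings at infinity. It does not pass through the points where these rulings meet the $L_i$. These properties persist for small $\alpha$ outside a fixed small neighbourhood of the origin.

Inside that neighbourhood $b_{\alpha,\zeta}$ is close to the Morse function $b_*$, so it has a unique critical point. By \eqref{eq:local} this point is at distance $O(|\alpha|^{p-1})$ from the origin, and the critical value is $\alpha^p+O(|\alpha|^{2p-2})$. So for $\alpha\neq0$ the curve is smooth in $\PP^1\times\PP^1$. Hence it is irreducible of genus $(p-1)^2$.

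To return to $\PP^2$, blow up $(\infty,\infty)$ and contract the two rulings at infinity to $Q_1$ and $Q_2$. This creates two ordinary $(p-1)$-fold points of $B$, transverse to the lines. The other intersections of $B$ with the lines are given by $b_{\alpha,\zeta}|_{L_i}=l_i^p$.
\end{proof}

\subsection{The germs and their resolution}\label{ss:germs}

Let $\alpha>0$ be a small rational number. One more smallness condition on $\alpha$ is imposed in Subsection~\ref{ss:twist}. For $j\in\Z/p$ put $b_j=b_{\alpha,\zeta}$ with $\zeta=e^{2\pi ij/p}$, and let $c_j$ be the form of degree $d$ corresponding to $qb_j$. With a generic rational linear form $\ell$ we define
\[
f_j=c_j+\ell^{d+1}.
\]
The Galois group of $\Q(e^{2\pi i/p})$ permutes the $f_j$ with $j\ne0$ transitively. Complex conjugation takes $f_j$ to $f_{-j}$. It therefore gives an orientation preserving diffeomorphism $F_j\to F_{-j}$, which reverses the orientation of the fibres of the plumbing.

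To obtain the minimal normal crossing resolution $\widetilde X$, blow up $\widetilde X_0$ once at each $Q_i$ and $p$ times at each point of type $A_{2p-1}$. The weighted dual graph $\Gamma$ does not depend on $j$. The new exceptional curves have self-intersection $-1$ or $-2$. The strict transforms of the $L_i$ are the only rational components with self-intersection less than $-2$. They form a cycle
\[
Z=L_1\cup L_2\cup L_3\cup L_4
\]
of length four, which is thus preserved by every automorphism of $\Gamma$. Besides its two neighbours in $Z$, each $L_i$ meets the curve over $Q_1$ or $Q_2$ and the last curve over its tangency point. It meets no other exceptional curve.

\section{A winding invariant of the boundary}\label{s:inv}

\subsection{Preliminary summary of the section}

Near the cycle $Z$ there is a preferred trivialization of the canonical bundle, given by a logarithmic form. We compare $\omega_{f_j}$ with it and obtain an element $\lambda\in\Z/p$, equal to $\pm j$. We then realize the diffeomorphisms of the link by families of complex surfaces. Such a family produces a contactomorphism, and $\lambda$ is constant along it. Proposition~\ref{pr:KM} completes the argument.

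\subsection{Definition and computation}

Let $S$ be a germ of a smooth complex surface along a compact normal crossing curve $E$ with weighted dual graph $\Gamma$. Let $U$ be a regular neighbourhood of the cycle $Z\subset E$. The restriction of $\Omega^2_S(Z)$ to $Z$ is the dualizing sheaf of a cycle of rational curves. So it has a nowhere zero holomorphic section over $Z$, unique up to a constant. Extend this section to a nowhere zero continuous section $\omega_Z$ over $U$.

Let $\tau$ be a continuous trivialization of $\Omega^2_S$ over $S\setminus E$. The map $\tau/\omega_Z:U\setminus E\to\C^*$ defines a class in $H^1(U\setminus E;\Z/p)$. This group contains
\[
H^1(U;\Z/p)=H^1(Z;\Z/p)\cong\Z/p
\]
as the subgroup of classes which vanish on the meridians of $E$. If the class of $\tau/\omega_Z$ lies in this subgroup, we denote it by $\lambda(\tau)$. As an element of $\Z/p$ it is defined up to sign, the sign depending on the direction of the cycle. Both the existence and the value of $\lambda(\tau)$ are constant in continuous families of triples $(S,E,\tau)$.

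\begin{prop}\label{pr:value}
On the resolution of $f_j$ we have $\lambda(\omega_{f_j})=\pm j$.
\end{prop}

\begin{proof}
By \eqref{eq:strict} we have $z_0\ell^{d+1}=-qb_j$ on $\widetilde X$. Since $d-3=2p$, this gives
\begin{equation}\label{eq:omega}
\omega_{f_j}=\pm z_0^{\,2-d}\,\frac{\dd x\wedge\dd y}{\ell^{d+1}}
=\pm\frac{1}{z_0^{2p}\,b_j}\cdot\frac{\dd x\wedge\dd y}{q}.
\end{equation}

We claim that $\dd x\wedge\dd y/q$ generates $\Omega^2(Z)$ near $Z$, so that it can serve as $\omega_Z$. On $\PP^1\times\PP^1$ this form has simple poles along the four lines and no other zeros or poles. This property is kept, for the strict transforms of the lines, when a smooth point of their union is blown up. That proves the claim wherever $\ell\ne0$. At a point of $Z$ where $\ell=0$, the functions $z_0,\ell$ are coordinates on $\widetilde X$ and $q$ is a unit times $z_0\ell^{d+1}$. There the form is a unit times $\dd z_0\wedge\dd\ell/z_0$, as required.

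The line at infinity meets the $L_i$ only at $Q_1$ and $Q_2$, and the blow-ups separate it from them. So $z_0$ has no zeros on $U\setminus E$, and the class of $z_0^{2p}$ is zero modulo $p$. It remains to find the class of $b_j$.

This function is meromorphic on $U$. It has zeros of order $p$ along the four curves over the tangency points which meet $Z$. It has poles of order $p$ along the two curves over $Q_1,Q_2$. It has no other zeros or poles on $U$. Hence $b_j^{1/p}$ is locally single valued on $U$, and the class of $b_j$ modulo $p$ is the monodromy of this root around the cycle. The functions $l_i$ in \eqref{eq:l} are branches of the root on the $L_i$. They agree at three vertices and differ by the factor $e^{2\pi ij/p}$ at the fourth.
\end{proof}

\subsection{Diffeomorphisms of the boundary}

\begin{prop}\label{pr:contact}
Let $K,K'$ be the links of $f_j,f_{j'}$. Let $\varphi:K\to K'$ be an orientation preserving diffeomorphism which preserves the plumbing structure and the orientation of the fibres. Then $\varphi$ is isotopic to a coorientation preserving contactomorphism $\varphi_1$ with
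\[
\lambda(\varphi_{1*}\omega_{f_j})=\pm\lambda(\omega_{f_j}).
\]
\end{prop}

\begin{proof}
Let $(S,E)$ and $(S',E')$ be the two resolutions. We join them by a smooth family of germs $(S_t,E_t)$, such that parallel transport of the punctured neighbourhoods $S_t\setminus E_t$ is homotopic to $\varphi$.

\emph{Step 1: linearizing the resolutions.} Choose disjoint bidiscs around the double points of $E$, with coordinates in which $E=\{w_1w_2=0\}$. Remove from each component $E_i$ smaller closed discs around its double points. What remains is a Stein curve. By \cite{DG}, a neighbourhood of it in $S$ is biholomorphic to a neighbourhood of the zero section in its normal bundle. So $S$ is glued from the bidiscs and these neighbourhoods, along products of an annulus and a disc, with no triple overlaps.

Write a gluing map as $(g_1(w_1,w_2),g_2(w_1,w_2))$, where $w_2$ and $g_2$ are the normal coordinates. Replace it by
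\[
\bigl(g_1(w_1,tw_2),\ t^{-1}g_2(w_1,tw_2)\bigr),\qquad 0\le t\le1 .
\]
Doing this for all gluing maps gives a smooth family. It joins $S$ to the surface $P$ obtained by plumbing the normal bundles $N_i$ of the $E_i$. The plumbing uses the chosen coordinates near the double points and the trivializations of the $N_i$ which they induce. The curve $E$ and these data are constant in the family. So the identification of the link with the plumbed $3$-manifold is constant up to homotopy. In the same way we join $S'$ to a plumbing $P'$.

\emph{Step 2: joining the plumbings.} On each plumbing torus $\varphi$ preserves both oriented fibrations. After an isotopy it is therefore the identity in the angular coordinates near these tori. After a further isotopy it commutes with the circle actions on the pieces. Number the components of $E'$ according to $\varphi$. Then $\varphi$ is induced by smooth isomorphisms $N_i\to N_i'$ of complex line bundles, which cover orientation preserving diffeomorphisms $E_i\to E_i'$. Near the double points these are the identity in the given coordinates and trivializations.

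Pull back the complex structure of $E_i'$ and the holomorphic structure of $N_i'$. Join the two complex structures on $E_i$ by a path which is constant near the double points. Join the two holomorphic structures on $N_i$ by the $(0,1)$-parts of a path of connections which are trivial near the double points. These structures are integrable, since $E_i$ is a curve. Plumbing them gives a family from $P$ to $P'$ whose parallel transport is $\varphi$. Together with Step 1 this yields the family $(S_t,E_t)$.

\emph{Step 3: the contact structures.} The intersection matrix of $\Gamma$ is negative definite. So there are integers $n_i>0$ such that $\mathcal O(-\sum n_iE_{i,t})$ has positive degree on every component of $E_t$. This bundle has a metric of positive curvature near $E_t$ \cite{Gr}. Positivity is an open and convex condition, so the metrics can be chosen smoothly in $t$.

Let $\psi_t$ be the logarithm of the squared norm of the canonical section of the dual bundle. It is strictly plurisubharmonic on $S_t\setminus E_t$. Near each point of $E_t$ it has the form
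\[
n_i\log|w_1|^2+n_{i'}\log|w_2|^2+(\text{a smooth function}),
\]
with only one logarithm at the smooth points of $E_t$. Hence it has no critical points close to $E_t$. For large $A$ the sets $\{\psi_t=-A\}$ thus form a smooth family of compact strictly pseudoconvex hypersurfaces.

On $S$ and $S'$ the plurisubharmonic function $\log\|z\|^2$ has the same local form, with other positive coefficients, because these resolutions factor through the blow-up of the origin. Linear interpolation with this function extends our family of hypersurfaces so that it starts at $K$ and ends at $K'$.

Gray's theorem now gives a contactomorphism $\varphi_1:K\to K'$ homotopic to $\varphi$. It is isotopic to $\varphi$, because $K$ is Haken \cite{Wa}. The Gray isotopy carries $\omega_{f_j}$ to a continuous family of trivializations of $\Omega^2$ over the $S_t\setminus E_t$. The invariant $\lambda$ is constant along this family.
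\end{proof}

\subsection{Distinguishing the Milnor fibres}

\begin{proof}[Proof of Theorem~\ref{th:main}(b)]
We saw in Subsection~\ref{ss:germs} that $F_j$ and $F_{-j}$ are diffeomorphic. Conversely, let $\Theta:F_j\to F_{j'}$ be a diffeomorphism. The graph $\Gamma$ contains a curve of positive genus, so Theorem~\ref{th:plumb} applies. Thus $\Theta$ preserves the orientation, and we may assume that it preserves the plumbing structure on the boundary. If it reverses the orientation of the fibres, we compose it with complex conjugation and replace $j'$ by $-j'$.

After an isotopy supported in a collar, $\Theta$ restricts to the contactomorphism $\varphi_1$ of Proposition~\ref{pr:contact}. By Proposition~\ref{pr:KM}, $\varphi_{1*}\omega_{f_j}$ is homotopic to $\omega_{f_{j'}}$. Hence $\lambda(\omega_{f_{j'}})=\pm\lambda(\omega_{f_j})$, and Proposition~\ref{pr:value} gives $j'=\pm j$.
\end{proof}

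\section{The topological equivalence}\label{s:top}

\subsection{Preliminary summary of the section}

We first give conditions under which a surgery along a $3$-torus does not change the homeomorphism type of an open book. Next we extend the construction of the Milnor open book from forms of degree $d$ to suitable smooth sections of $\mathcal O(d)$. In this larger class $c_j$ can be deformed to a section which differs from a model of $c_0$ only by $n$ twists along an annulus. Here $n$ is any prescribed integer congruent to $j$ modulo $p$. For $n$ divisible by $d(d+1)(d-4)$ the twisting is a surgery of the required kind, and this number is prime to $p$.

\subsection{Surgery along a 3-torus}

Consider two open books as in Subsection~\ref{ss:ob}, on $5$-spheres
\[
\Sigma=M\cup(T^3\times D^2),\qquad \Sigma'=M\cup_\psi(T^3\times D^2).
\]
We assume that they coincide on $M$, which contains the binding $K$. On $T^3\times D^2$ both are given by one homomorphism $\pi:T^3\to S^1$, whose kernel $T$ is a connected $2$-torus. The gluing map is $\psi(t,s)=(t+\gamma(s),s)$ for a loop $\gamma:\partial D^2\to T$. We also write $\gamma$ for the class of this loop.

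\begin{prop}\label{pr:surgery}
Suppose that the following conditions hold.
\begin{enumerate}[(1)]
\item The inclusion $T^3\times\{\mathrm{pt}\}\subset\partial M$ induces the zero map $H_2(T^3)\to H_2(M)$.
\item The class $\gamma$ is divisible by $2$.
\item For some $\theta\in H_1(T^3)$ with $\pi_*\theta=1$, the class $\theta\times\gamma$ is zero in $H_2(\Sigma\setminus K)$.
\end{enumerate}
Then there is an orientation preserving homeomorphism $\Sigma\to\Sigma'$ carrying one open book to the other.
\end{prop}

\begin{proof}
We verify the hypotheses of Proposition~\ref{pr:top}. The meridians of $T^3$ in $\Sigma$ and $\Sigma'$ are $\mu=\partial D^2$ and $\mu'=\mu+\gamma$. The pages $F$ and $F'$ are obtained from $F^\circ=F\cap M$ by attaching $T\times D^2$.

\emph{The isomorphism.} In both pages the class of $T$ is fixed by the monodromy, so it lies in the radical. The exact sequence of the pair $(F,F^\circ)$ then gives $H_1(F^\circ)\cong\Z$ and
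\[
0\to H_1(T)\xrightarrow{\ a\mapsto a\times\mu\ }H_2(F^\circ)\to H_2(F)\to0 .
\]
The same holds for $F'$, with $\mu'$ in place of $\mu$.

The map $a\mapsto a\times\mu$ is an isomorphism $H_1(T^3)\to H_2(M)$, since $\Sigma$ is a sphere. Let $\kappa$ be its inverse; we also apply it to classes in $H_2(F^\circ)$. By (1) we have $\kappa(a\times\mu)=\kappa(a\times\mu')=a$. Moreover $H_1(T^3)=H_1(T)\oplus\Z\theta$. Hence the subgroup
\[
H=\{x\in H_2(F^\circ):\ \kappa(x)\in\Z\theta\}
\]
maps isomorphically onto both $H_2(F)$ and $H_2(F')$. This defines an isomorphism $\Lambda:H_2(F)\to H_2(F')$.

\emph{The Seifert forms.} A $2$-cycle $y$ in the interior of $M$ is homologous in $M$ to $\kappa(y)\times\mu$, which bounds $\kappa(y)\times D^2$ in $\Sigma$. So for $a,a'\in H_1(T^3)$ we have
\begin{equation}\label{eq:lk}
\lk_\Sigma(a\times a',y)=\pm\,a\wedge a'\wedge\kappa(y)\in H_3(T^3)=\Z .
\end{equation}
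Let $x,y\in H$. Choose $3$-chains $A$ and $A_0$ in $M$ with
\[
\partial A=x-\kappa(x)\times\mu,\qquad \partial A_0=\kappa(x)\times\gamma .
\]
The chain $A_0$ exists by (1). Then $\lk_\Sigma(x,y^+)=A\cdot y^+$ and $\lk_{\Sigma'}(x,y^+)=(A-A_0)\cdot y^+$. By \eqref{eq:lk} the difference is $\pm\kappa(x)\wedge\gamma\wedge\kappa(y)$. This is zero, because $\kappa(x)$ and $\kappa(y)$ are multiples of $\theta$. So $\Lambda$ preserves the Seifert forms.

\emph{The boundary.} Let $R=\Z$ or $\Z/N$. As $H_1(F^\circ)$ is free, $H_2(F^\circ;R)=H_2(F^\circ)\otimes R$. For $x$ in this group write $\kappa(x)=a+k\theta$ with $a\in H_1(T;R)$. Then $x-a\times\mu\in H\otimes R$. In $F'$ we have $a\times\mu=-a\times\gamma$. Using \eqref{eq:lk} we get
\[
\Lambda[x]_F=[x]_{F'}+[a\times\gamma]_{F'}=[x]_{F'}\pm\lk_\Sigma(\theta\times\gamma,x)\,[T].
\]
If $x$ comes from $H_2(K;R)$, the last term vanishes by (3).

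\emph{The spin structures.} By (2), $\psi$ is isotopic to a linear automorphism of $T^4$ which is congruent to the identity modulo $2$. Such a map preserves every spin structure of $T^4$. So the spin structure which $\Sigma$ induces on $M$ extends over $\Sigma'$. By uniqueness it is the one induced by $\Sigma'$. In particular, the two spin structures on $K$ agree.
\end{proof}

\subsection{Open books of smooth sections}

We regard a smooth section of $\mathcal O(k)$ over $\PP^2$ as a function on the unit sphere $S^5$ which has weight $k$ for the Hopf action. Call a smooth section $c$ of $\mathcal O(d)$ \emph{tame} if it satisfies two conditions.
\begin{itemize}
\item It is transverse to the zero section away from finitely many singular points.
\item Near each singular point it is a nowhere zero smooth multiple of a holomorphic function, whose zero set has a singularity of type $A_k$ or an ordinary multiple point.
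\end{itemize}
A \emph{tame family} is a smooth family of tame sections over a compact interval, in which all these local data vary smoothly and the singularity types are constant.

\begin{lem}\label{le:tame}
Let $c$ be tame, and let $e$ be a smooth section of $\mathcal O(d+1)$ which is nonzero at the singular points of $c$. For small $\epsilon>0$ the function $G=c+\epsilon e$ defines an open book, with binding $G^{-1}(0)$ and fibration $G/|G|$. Its diffeomorphism type does not depend on $e$ and $\epsilon$, and is constant in tame families.
\end{lem}

\begin{proof}
Let $\nabla$ denote the derivative in the directions orthogonal to the Hopf circles. Let $\nu(c)$ be the smaller singular value of the real linear map $\nabla c$ to $\C$. For the singularity types allowed, a local holomorphic equation $g(w)$ satisfies $|g|\le\mathrm{const}\cdot|w|\,|\dd g|$. So for any given $A$ we have $\nu(c)\ge A|c|$ on some neighbourhood of the singular points. Outside this neighbourhood $\nu(c)$ is bounded below wherever $|c|$ is small.

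Where $G\ne0$, the derivative of $\arg G$ along the Hopf circles is $d+\operatorname{Re}(\epsilon e/G)$. Consider a point where this derivative vanishes or where $G=0$. There $|G|\le\epsilon|e|/d$, and hence
\[
\epsilon|e|/2\le|c|\le2\epsilon|e| .
\]
Near the singular points $|e|$ is bounded below. So if $A$ is large and then $\epsilon$ is small, we have $\nu(c)>\epsilon\|\nabla e\|$ at every such point. Thus $\nabla G$ is surjective there. It follows that $0$ is a regular value of $G$ and that $\arg G$ has no critical points.

These estimates are uniform in a tame family, and any two choices of $e$ at its ends can be joined along it. A smooth family of such functions $G$ is trivialized by a vector field which preserves $G$ near the binding and $\arg G$ everywhere.
\end{proof}

On the unit sphere we have $f_j(\epsilon z)=\epsilon^d(c_j+\epsilon\ell^{d+1})(z)$. Hence the open book of the tame section $c_j$ is the Milnor open book of $f_j$.

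\subsection{Twisting along an annulus}\label{ss:twist}

We work near the vertex $x=y=0$. Put $r=2\alpha$. Substitute $rx,ry$ for $x,y$, and divide the functions $b_{\alpha,\zeta}$ and $b_*$ by $r^2$. These rescaled coordinates are used in the rest of the section. On the bidisc $\BB=\{|x|,|y|\le4\}$ the section $c_j$ is a nowhere zero multiple of $xy\,b_j$. By \eqref{eq:local},
\[
b_j=xy\,v+\eta\Bigl(\bigl(\tfrac12+x\bigr)^p+\bigl(\tfrac12+\zeta^{-1}y\bigr)^p-2^{-p}\Bigr),
\qquad \eta=r^{p-2},\quad v=1+O(r).
\]
Fix a small $\delta_0>0$. Let $\mathcal A$ be the set of smooth functions $b$ on $\BB$ with the following properties.
\begin{enumerate}[(i)]
\item The $C^2$ distance between $b$ and $xy$ is less than $\delta_0$.
\item On the unit bidisc $b$ is holomorphic, with $b(x,0)=\eta(\frac12+x)^p$ and $b(0,y)=\eta(\frac12+\rho y)^p$ for some $\rho$ with $|\rho|=1$.
\item The function $b$ has no other zeros on the axes.
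\end{enumerate}
By (i) and (ii), the differential of $b\in\mathcal A$ is surjective except at one point. This point is at distance $O(\eta)$ from the origin, and the value of $b$ there is $2^{-p}\eta+O(\eta^2)$. This is nonzero for small $r$. So $xy\,b$ is tame on $\BB$, with one node and two points of type $A_{2p-1}$. Smooth paths in $\mathcal A$ give tame families on $\BB$.

Choose smooth functions $\sigma,\chi:[0,\infty)\to[0,1]$ as follows. We take $\sigma=1$ on $[0,1]$ and $\sigma=0$ on $[2,\infty)$. We take $\chi=1$ near $[0,2]$ and $\chi=0$ near $[3,\infty)$. Put $g(x)=\eta(\frac12\sigma(|x|)+x)^p$. For $n\in\Z$ and $|x|,|y|\le3$ define
\[
b^{(n)}=xy+\sigma(|y|)\,g(x)+\sigma(|x|)\,e^{2\pi in\chi(|y|)}g(y)-\sigma(|x|)\sigma(|y|)\,g(0).
\]
Its restrictions to the axes are $g(x)$ and $e^{2\pi in\chi(|y|)}g(y)$. On the rest of $\BB$ the formula does not depend on $n$, and it agrees with $b_*$ on the axes. There we interpolate between the formula and $b_*$ by a fixed cut-off function, so that $b^{(n)}=b_*$ near $\partial\BB$. For fixed $n$ and small $r$ we have $b^{(n)}\in\mathcal A$.

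Let $c^{(n)}$ be the section given by $qb^{(n)}$ on $\BB$ and by $qb_*$ elsewhere. Inside $\BB$ we deform the nowhere zero factor in front of $xy\,b^{(n)}$, independently of $n$, so that $c^{(n)}=xy\,b^{(n)}$ for $|x|,|y|\le3$.

\begin{lem}\label{le:model}
Let $n\equiv j \pmod p$. If $r$ is small enough, then $c_j$ and $c^{(n)}$ are joined by a tame family.
\end{lem}

\begin{proof}
We use three deformations. All of them stay within $C^2$ distance $O(r)$ of $xy$ on $\BB$, so condition (i) holds throughout.

First, in the formula for $b_{\alpha,\zeta}$ replace the parameter $\alpha$ by the function
\[
\alpha\bigl(1-t+t\,\sigma(|x|)\sigma(|y|)\bigr),\qquad 0\le t\le1 .
\]
Outside $\BB$ this is the algebraic family $b_{(1-t)\alpha,\zeta}$, which is tame there by Lemma~\ref{le:curves}. On $\BB$ it is a path in $\mathcal A$. At its end the function equals $b_*$ outside the bidisc of radius $2$. Its restrictions to the axes are then $g(x)$ and $g_0(y)$, where
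\[
g_s(y)=\eta\Bigl(\tfrac12\sigma(|y|)+e^{2\pi is\chi(|y|)/p}\,\zeta^{-1}y\Bigr)^p .
\]

Second, add the function $\sigma(|x|)\bigl(g_s(y)-g_0(y)\bigr)$, where $s$ runs from $0$ to $n$. This function is holomorphic on the unit bidisc, and it vanishes on the axis $y=0$ and near $\partial\BB$. So we remain in $\mathcal A$. Since $\zeta=e^{2\pi in/p}$, we have $g_n(y)=e^{2\pi in\chi(|y|)}g(y)$.

The resulting function agrees with $b^{(n)}$ on the axes and near $\partial\BB$. The segment joining the two functions lies in $\mathcal A$, and it is our third deformation. The change of the nowhere zero factor is also a tame family.
\end{proof}

We have $d\equiv3$, $d+1\equiv4$ and $d-4\equiv-1$ modulo $p$. So for each $j$ we can fix an integer $k=k_j$ with
\begin{equation}\label{eq:k}
(d+1)(d-4)\mid k,\qquad kd\equiv j\pmod p .
\end{equation}
We take $\alpha$ so small that Lemma~\ref{le:model} holds for $n=0$ and for the finitely many integers $n=k_jd$. This is the condition announced in Subsection~\ref{ss:germs}.

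\subsection{Comparing the open books}

\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
It is enough to compare $f_j$ with $f_0$. Let $k=k_j$ and $n=kd$. By Lemmas~\ref{le:tame} and \ref{le:model}, we may compare the open books of $c^{(n)}$ and $c^{(0)}$ instead. We use the same section $e$ for both, supported in small neighbourhoods of the singular points. Denote the resulting functions by $G^{(n)}$ and $G^{(0)}$.

Over the affine chart we use the coordinates $x$, $y$ and $\vartheta=\arg z_0$ on $S^5$. Note that $|z_0|$ depends only on $|x|$ and $|y|$. Consider the following subsets of $S^5$:
\[
V=\{|x|\le2,\ 2\le|y|\le3\},\qquad \mathcal N=\{2\le|x|\le3,\ 2\le|y|\le3\}.
\]
The functions $G^{(n)}$ and $G^{(0)}$ agree outside $V$. On $V\cup\mathcal N$ we have
\[
G^{(n)}=z_0^d\,xy\bigl(xy+\eta\,\sigma(|x|)\,e^{2\pi in\chi(|y|)}y^p\bigr).
\]

After rounding corners, $\mathcal N=T^3\times D^2$. Let $t_x,t_y,t_0\in H_1(T^3)$ be the circles of $\arg x$, $\arg y$ and $\vartheta$. On $\mathcal N$ both functions equal $z_0^dx^2y^2$. So both fibrations are given there by the homomorphism $\pi$ with values $2,2,d$ on this basis. Its kernel is connected, since $d$ is odd.

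Let $M$ be the complement of the interior of $\mathcal N$. Define a diffeomorphism $\mathcal R$ of $M$ to be the identity outside $V$, and on $V$ by
\[
\mathcal R(x,y,\vartheta)=\bigl(e^{2\pi ikd\chi(|y|)}x,\ y,\ \vartheta-4\pi k\chi(|y|)\bigr).
\]
This formula gives the identity near $|y|=2$ and near $|y|=3$, so $\mathcal R$ is smooth. Substitution shows that $G^{(n)}\circ\mathcal R=G^{(0)}$. On $\partial\mathcal N$ the map $\mathcal R$ is the translation by a loop in $\ker\pi$. Up to sign, the class of this loop is
\[
\gamma=k\,(d\,t_x-2t_0).
\]
So the two open books are related as in Proposition~\ref{pr:surgery}, with $\Sigma$ carrying the open book of $G^{(0)}$. We check the three conditions.

For (1), place the coordinate $2$-tori at $|x|=|y|=2$. Each of them bounds a solid torus in $M$, obtained by shrinking $|x|$ or $|y|$ to $0$. Condition (2) holds because $d+1$ is even and divides $k$.

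For (3), take $\theta=t_0-(p+1)t_x$. Then $\pi_*\theta=d-2p-2=1$, and
\[
\theta\times\gamma=k\,(t_0\times t_x).
\]
The torus $t_0\times t_x$ bounds the solid torus $\{|x|\le2,\ y=2\}$. This solid torus meets $K$ transversally in two Hopf circles. One lies over a point of $L_4$, and the other over a point of the deformed curve $B$. Along the tame family of Lemma~\ref{le:model}, and the change of $e$ to $\ell^{d+1}$, these circles correspond to the meridians $m_{L_4}$ and $m_B$ of Subsection~\ref{ss:sis}. So the isomorphism
\[
H_2(S^5\setminus K)\cong H_3(S^5,S^5\setminus K)\cong H_1(K)
\]
takes $t_0\times t_x$ to $\pm m_{L_4}\pm m_B$. The degree of $B$ is $d-4$. By Lemma~\ref{le:tors} and \eqref{eq:k}, both meridians are annihilated by $k$. This proves (3).

Proposition~\ref{pr:surgery} now gives a homeomorphism between the two Milnor open books. Its cone is a homeomorphism of $(\C^3,0)$ which carries $\{f_0=0\}$ onto $\{f_j=0\}$.
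\end{proof}

\section{Final remark and open questions}\label{s:que}

The links of the $f_j$ have the same plumbing graph, so they are contactomorphic by Proposition~\ref{pr:contact}. Thus $F_0,\dots,F_{(p-1)/2}$ are exotic Stein fillings of one contact manifold, and each of them is the Milnor fibre of a hypersurface singularity. The distinction between them is lost after one suspension. Indeed, the germs $f_j+z_3^2$ have isomorphic Seifert forms, so their Milnor fibres are diffeomorphic by \cite{Du,Ka}.

\begin{question}
Are there topologically equivalent finitely determined germs $(\C^2,0)\to(\C^3,0)$ whose images have non-diffeomorphic Milnor fibres?
\end{question}

\noindent In the construction of $\partial F$ described in \cite{PT}, every untwisted component of the double curve closes a cycle in the plumbing graph. So there is room for an invariant like $\lambda$. Our construction does not carry over directly, because the curve $B$ has positive genus, while the normalization of such an image is smooth.

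\begin{question}
Does the embedded topological type of an isolated surface singularity determine its Milnor fibre up to diffeomorphism if the link is a rational homology sphere?
\end{question}

\noindent In that case the contact structure of the link has only one trivialization up to homotopy, so Proposition~\ref{pr:KM} gives no information.

\begin{thebibliography}{99}

\bibitem{AO} A. Akhmedov, B. Ozbagci, \emph{Singularity links with exotic Stein fillings}, J. Singul. 8 (2014), 39--49.

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, \emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.

\bibitem{Ar} E. Artal Bartolo, \emph{Sur les couples de Zariski}, J. Algebraic Geom. 3 (1994), 223--247.

\bibitem{AFG} E. Artal Bartolo, V. Florens, B. Guerville-Ball\'e, \emph{A topological invariant of line arrangements}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017), 949--968.

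\bibitem{ADK} D. Auroux, S. K. Donaldson, L. Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003), 185--203.

\bibitem{Bo} S. Boyer, \emph{Simply-connected 4-manifolds with a given boundary}, Trans. Amer. Math. Soc. 298 (1986), 331--357.

\bibitem{CNP} C. Caubel, A. N\'emethi, P. Popescu-Pampu, \emph{Milnor open books and Milnor fillable contact 3-manifolds}, Topology 45 (2006), 673--689.

\bibitem{DG} F. Docquier, H. Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. 140 (1960), 94--123.

\bibitem{Du} A. H. Durfee, \emph{Fibered knots and algebraic singularities}, Topology 13 (1974), 47--59.

\bibitem{Gr} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962), 331--368.

\bibitem{Ka} M. Kato, \emph{A classification of simple spinnable structures on a 1-connected Alexander manifold}, J. Math. Soc. Japan 26 (1974), 454--463.

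\bibitem{KLMM} H. Konno, J. Lin, A. Mukherjee, J. Mu\~noz-Ech\'aniz, \emph{The monodromy diffeomorphism of weighted singularities and Seiberg--Witten theory}, arXiv:2411.12202.

\bibitem{KM} P. B. Kronheimer, T. S. Mrowka, \emph{Monopoles and contact structures}, Invent. Math. 130 (1997), 209--255.

\bibitem{La} H. B. Laufer, \emph{On $\mu$ for surface singularities}, Proc. Sympos. Pure Math. 30, Part 1 (1977), 45--49.

\bibitem{Le} L\^e D\~ung Tr\'ang, \emph{Calcul du nombre de cycles \'evanouissants d'une hypersurface complexe}, Ann. Inst. Fourier 23 (1973), 261--270.

\bibitem{LM} P. Lisca, G. Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997), 509--525.

\bibitem{Lu} I. Luengo, \emph{The $\mu$-constant stratum is not smooth}, Invent. Math. 90 (1987), 139--152.

\bibitem{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, Princeton, 1968.

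\bibitem{Ne} W. D. Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. 268 (1981), 299--344.

\bibitem{OP} P. Orson, M. Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, J. Differential Geom. (2025); arXiv:2207.05986.

\bibitem{PT} G. Pint\'er, T. Terpai, \emph{The boundary of the Milnor fibre and a linking invariant of finitely determined germs}, arXiv:2304.12672.

\bibitem{PP} P. Popescu-Pampu, \emph{The geometry of continued fractions and the topology of surface singularities}, Adv. Stud. Pure Math. 46 (2007), 119--195.

\bibitem{Sa1} O. Saeki, \emph{Topological types of complex isolated hypersurface singularities}, Kodai Math. J. 12 (1989), 23--29.

\bibitem{Sa2} O. Saeki, \emph{Theory of fibered 3-knots in $S^5$ and its applications}, J. Math. Sci. Univ. Tokyo 6 (1999), 691--756.

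\bibitem{Sh} I. Shimada, \emph{Equisingular families of plane curves with many connected components}, Vietnam J. Math. 31 (2003), 193--205.

\bibitem{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.

\end{thebibliography}

\end{document}
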